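\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\parskip \medskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\rg}{\rho_{\mathrm{gas}}}
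\newcommand{\rl}{\rho_{\mathrm{liq}}}
\DeclareMathOperator{\Per}{Per}

\begin{document}

\title{Spherical droplets in the continuum Widom--Rowlinson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We place $N$ particles in the $d$-dimensional torus of side length $L$ and give them the Widom--Rowlinson energy, which is the volume of the union of the unit balls around them. We fix $d\ge2$ and a low temperature, and let $L\to\infty$ with $N/L^d$ tending to a density between those of the gas and the liquid. We prove that the two phases separate with high probability, and that the region filled by the liquid solves the Euclidean isoperimetric problem in the torus. In particular, a droplet that takes up a small fraction of the volume is asymptotically a round ball. We also find the exact surface-order cost of phase separation, treat mixtures of any number of species, and prove a corresponding result for the random geometric graph in its whole supercritical phase.
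\end{abstract}

\section{Introduction}

This paper is about the shape of a liquid that coexists with its vapour, in a system whose particles are not tied to a lattice. The model is defined as follows. Throughout, $d\ge 2$, $\Lambda_L=(\R/L\Z)^d$ and $\T=\Lambda_1$. We write $|\cdot|$ for volume and $\#$ for cardinality.

\begin{definition}[Widom--Rowlinson fluid]
The fluid with $N$ particles at inverse temperature $\beta$ is the random set $X=\{x_1,\dots,x_N\}\subset\Lambda_L$ whose points have joint density proportional to
\[
\exp\Big(-\beta\,\Big|\bigcup_{i=1}^N B(x_i,1)\Big|\Big).
\]
\end{definition}

This interaction, introduced in~\cite{WR}, is attractive, has finite range and is invariant under rotations. Ruelle~\cite{Ruelle} proved that it produces a liquid--vapour transition when $\beta$ is large. Thermodynamics predicts that at intermediate densities the liquid gathers into a region of least surface area. The next definition lets us say this precisely.

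\begin{definition}[Profiles and partitions]
Divide $\Lambda_L$ into cubes of side length $L/\lfloor L/(\log L)^3\rfloor$, called \emph{tiles}. The \emph{profile} of a finite set $X\subset\Lambda_L$ is the function $\sigma[X]\in L^1(\T)$ whose value at $u$ is $\#(X\cap Q)/|Q|$, where $Q$ is the tile containing $Lu$.

A \emph{partition} $\bE=(E_1,\dots,E_m)$ is a partition of $\T$ into sets of finite perimeter, considered up to null sets. We put $\Per(\bE)=\frac12\sum_i\Per(E_i)$, where $\Per$ is the Euclidean perimeter. For a probability vector $\bv$, let $I(\bv)$ be the minimum of $\Per(\bE)$ subject to $|E_i|=v_i$ for all $i$, and let $\mathcal M(\bv)$ be the set of minimisers.
\end{definition}

Our main result confirms the prediction.

\begin{theorem}\label{thm:fluid}
Let $d\ge2$. There is $\beta_0$ such that for every $\beta\ge\beta_0$ there are constants $0<\rg<\rl$ with the following property. Let $v\in(0,1)$ and suppose that $N/L^d\to v\rl+(1-v)\rg$ as $L\to\infty$. Then
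\[
\inf_{E}\big\|\sigma[X]-\rl\one_E-\rg\one_{E^c}\big\|_1\longrightarrow0\quad\text{in probability},
\]
where $E$ ranges over the subsets of $\T$ of volume $v$ and least perimeter. If $v$ is at most a constant $v_d>0$ depending only on $d$, these sets are the Euclidean balls of volume $v$.
\end{theorem}

The fluid is a marginal of a model built on the random geometric graph. For a locally finite set $\omega$, let $G(\omega)$ be the graph joining points of $\omega$ at distance at most $1$. We call its components \emph{clusters} and write $k(\omega)$ for their number.

\begin{definition}[Continuum random-cluster model]
Let $q\ge1$ be an integer, let $z>0$, and let $\Lambda$ be a torus or a bounded Borel subset of $\R^d$. Under $\PP_\Lambda$ the set $\omega\subset\Lambda$ has density proportional to $q^{k(\omega)}$ with respect to the Poisson process of intensity $z$. Given $\omega$, the clusters receive independent uniform colours from $\{1,\dots,q\}$, and $\omega_i$ is the set of points of colour $i$. We write $\PP_L=\PP_{\Lambda_L}$.
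\end{definition}

The sets $\omega_1,\dots,\omega_q$ form the Widom--Rowlinson mixture: they are independent Poisson processes of intensity $z$, conditioned so that points of different colours are more than $1$ apart~\cite{CCK,GH}. Take $q=2$ and $z=\beta$. Integrating out $\omega_2$ shows that $\omega_1$, conditioned on $\#\omega_1=N$, is the fluid. So Theorem~\ref{thm:fluid} is a case of the following.

\begin{theorem}\label{thm:mixture}
Let $d,q\ge2$. There is $z_0$ such that for every $z\ge z_0$ there are constants $0<\rg<\rl$ and $\tau\in(0,\infty)$ with the following property. Let $\bv=(v_1,\dots,v_q)$ be a probability vector with positive entries. For $i<q$ let $N_i$ be integers with $N_i/L^d\to v_i\rl+(1-v_i)\rg$, and let $\mathcal N_L=\{\#\omega_i=N_i\text{ for all }i<q\}$. Then
\[
\lim_{L\to\infty}L^{1-d}\log\PP_L(\mathcal N_L)=-\tau I(\bv),
\]
and, conditionally on $\mathcal N_L$,
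\[
\inf_{\bE\in\mathcal M(\bv)}\sum_{i=1}^q\big\|\sigma[\omega_i]-\rl\one_{E_i}-\rg\one_{E_i^c}\big\|_1\longrightarrow0\quad\text{in probability}.
\]
\end{theorem}

For example, when $d=q=3$ and $v_1=v_2$ is small, the minimisers are standard double bubbles~\cite{double}.

For $q=1$ the model is the random geometric graph, and our argument works for every intensity above the percolation threshold $z_c$. Let $\theta$ be the mean number of points of the infinite cluster per unit volume, let $\cC_1,\cC_2$ be the two clusters in $\Lambda_L$ with the most points, and let $\gamma_d$ be the volume of the unit ball.

\begin{theorem}\label{thm:rgg}
Let $d\ge2$, $q=1$ and $z>z_c$. There is $\tau\in(0,\infty)$ such that for all $0<v\le v_d$,
\[
\lim_{L\to\infty}L^{1-d}\log\PP_L\big(\#\cC_1\le(1-v)\theta L^d\big)=-\tau\,d\gamma_d^{1/d}v^{1-1/d}.
\]
Conditionally on this event, $\inf_B\big(\|\sigma[\cC_1]-\theta\one_{B^c}\|_1+\|\sigma[\cC_2]-\theta\one_B\|_1\big)\to0$ in probability, where $B$ ranges over the balls of volume $v$.
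\end{theorem}

On the lattice, results of this kind are known as the Wulff construction. They are due to Alexander, Chayes and Chayes~\cite{ACC} and Dobrushin, Koteck\'y and Shlosman~\cite{DKS} in the plane, and to Cerf~\cite{Cerf}, Bodineau~\cite{Bodineau} and Cerf and Pisztora~\cite{CP1,CP2} in higher dimensions. There the surface tension depends on the direction. Spheres appear for lattice models with Kac potentials, in the limit of infinite interaction range~\cite{ABCP,BBBP}.

For the continuum Widom--Rowlinson model, Chayes, Chayes and Koteck\'y~\cite{CCK} proved the existence of an interfacial tension. Den Hollander, Jansen, Koteck\'y and Pulvirenti~\cite{HJKP} gave a fine analysis of a nearly circular critical droplet in the plane. In their regime the torus is fixed and the temperature tends to zero, so the radius of the droplet stays comparable to the range of the interaction. We know of no earlier proof that macroscopic droplets are round in a continuum particle system at a fixed temperature and a fixed interaction range. For the random geometric graph, surface-order bounds without the sharp constant are due to Penrose and Pisztora~\cite{PenPis}. We do not reach the critical temperature when $q\ge2$.

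\section{Proof overview and preliminary results}

From now on, either $q=1$ and $z>z_c$, or $q\ge2$ and $z\ge z_0(d,q)$, where $z_0$ is sufficiently large. All three theorems rest on one statement about how the big clusters of $G(\omega)$ can be arranged.

\begin{definition}[Labellings]
Let $R=(\log L)^2$. A cluster is \emph{large} if its diameter is at least $R$, and \emph{small} otherwise. An \emph{$m$-labelling} is a map from the large clusters to $\{1,\dots,m\}$. Its profile is $f=(f_1,\dots,f_m)$, where $f_i$ is the profile of the union of the large clusters with label $i$. We write $\|f\|=\sum_i\|f_i\|_1$ and $\one_\bE=(\one_{E_1},\dots,\one_{E_m})$.
\end{definition}

\begin{proposition}\label{prop:ldp}
There are constants $\theta,\tau\in(0,\infty)$ such that the following holds for every $m\ge2$. For $\cF\subset L^1(\T)^m$, let $p_L(\cF)$ be the $\PP_L$-probability that some $m$-labelling has its profile in $\cF$, and let $J(\cF)=\inf\{\Per(\bE):\theta\one_\bE\in\cF\}$. Then
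\begin{align*}
\limsup_{L\to\infty}L^{1-d}\log p_L(\cF)&\le-\tau J(\cF)\quad\text{if $\cF$ is closed},\\
\liminf_{L\to\infty}L^{1-d}\log p_L(\cF)&\ge-\tau J(\cF)\quad\text{if $\cF$ is open}.
\end{align*}
\end{proposition}

We prove this in Section~\ref{sec:surface}, using two ideas from the work of Haaland and \v{S}arkovi\'c~\cite{HS} on isoperimetry in the random geometric graph, which in turn adapts an argument of Pete~\cite{Pete}. The first is cluster repulsion. Different large clusters can only approach each other along a set of bad blocks with few $*$-components, and such a set is exponentially unlikely in its size. For us this turns every labelling into a partition of bounded perimeter. The second is a surgery, in which one deletes the points in a few boxes, pays a constant factor for each box, and counts the possible sets of boxes. In~\cite{HS} this gives the order of magnitude of a boundary. We apply it to a vanishing fraction of an interface, so that it leaves the leading constant unchanged. It lets us seal an approximate interface, and also join small flat interfaces into a closed surface.

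The passage from these local estimates to a variational problem follows the scheme of~\cite{Cerf,Bodineau,CP1,CP2}. Those papers rely on the FKG inequality, and those on spin systems also use monotonicity in the boundary condition. Neither is available for the continuum random-cluster model with $q\ge2$, since a new point may either create a cluster or merge several. We replace them by the surgery and by a decoupling inequality, proved in Section~\ref{sec:decoupling}. Finally, in Section~\ref{sec:shape} we fix the particle numbers exactly, by using the freedom to recolour isolated points.

Notation: Constants $c,C$ may change from line to line and depend only on $d,q,z$. We write $S^K$ for the closed $K$-neighbourhood of a set $S$. Cubes of a grid are half-open, and two of them are \emph{$*$-adjacent} if their closures meet. Let $\gamma$ be a finite $*$-connected set of cubes of a grid in $\R^d$. Its \emph{hull} is the complement of the infinite $*$-component of $\gamma^c$, and its \emph{rim} is the set of cubes outside the hull that are $*$-adjacent to the hull. A cube of the hull that is $*$-adjacent to the rim belongs to $\gamma$. The rim is $*$-connected, because the boundary of the hull is connected by the unicoherence of $\R^d$ \cite[Chapter~9]{Penrose}. We use the same terms for sets of diameter $o(L)$ in $\Lambda_L$.

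The rest of this section collects four lemmas. Put $z_-=zq^{-3^d}$ and $z_+=zq$. We take $z_0$ so large that $z_->z_c$.

\begin{lemma}\label{lem:energy}
Let $U\subset\Lambda$ be a Borel set. Given $\omega\setminus U$, the set $\omega\cap U$ lies stochastically between the Poisson processes on $U$ of intensities $z_-$ and $z_+$. Consequently, for every event $A$,
\begin{equation}\label{eq:delete}
\PP_\Lambda(\omega\setminus U\in A)\le e^{z_+|U|}\,\PP_\Lambda(\omega\in A,\ \omega\cap U=\emptyset).
\end{equation}
\end{lemma}

\begin{proof}
A unit ball meets at most $3^d$ clusters, so adding a point changes $k$ by an amount in $[-3^d,1]$. The conditional intensity therefore lies in $[z_-,z_+]$, and an ordering of conditional intensities implies stochastic domination~\cite{GK}. For~\eqref{eq:delete}, note that given $\omega\setminus U$, the set $U$ is empty with probability at least $e^{-z_+|U|}$.
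\end{proof}

\begin{lemma}\label{lem:decoupling}
Let $S\subset\R^d$ be convex with diameter at most $D$, where $D\ge1$, and let $K\ge1$. Let $\Lambda,\Lambda'$ be two domains, and place $S^K$ inside each of them by a rigid motion. For a torus $\Lambda_L$ we require $D+2K<L/2$. Then for every event $A$ determined by $\omega\cap S$ and all boundary conditions $\xi,\xi'$,
\[
\PP_\Lambda(A\mid\omega\setminus S^K=\xi)\ge(1-CD^de^{-cK})\,\PP_{\Lambda'}(A\mid\omega\setminus S^K=\xi').
\]
\end{lemma}

It follows that, as $\Lambda$ increases to $\R^d$, the law of $\omega$ converges in total variation on each bounded set. The limit $\PP_\infty$ is invariant under translations and rotations. Lemma~\ref{lem:decoupling} remains true with either conditional probability replaced by $\PP_\infty(A)$, and~\eqref{eq:delete} holds for $\PP_\infty$ when $U$ is bounded and $A$ depends on a bounded region.

Under $\PP_\infty$, let $\rho$ be the intensity of $\omega$, let $\iota$ be the intensity of its isolated points, and let $\theta_R$ be the intensity of the points in clusters of diameter at least $R$. Define
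\[
\theta=\lim_{R\to\infty}\theta_R,\qquad \rg=\frac{\rho-\theta}{q},\qquad \rl=\rg+\theta .
\]
We have $\theta>0$ because $z_->z_c$. The bounds on the conditional intensity give $\iota>0$, and hence $\rg>0$.

For $U\subset\Lambda_L$, let $Y(U)$ denote any one of the following: the number of points of $U$ in large clusters, the number in small clusters of a given colour, or the number that are isolated. Correspondingly, let $y$ be $\theta_R$, $(\rho-\theta_R)/q$ or $\iota$. Let $\cT_\delta$ be the event that the union of the large clusters has profile within $\delta$ of the constant $\theta$ in $L^1$, and that for each colour the union of the small clusters of that colour has profile within $\delta$ of $\rg$. The next lemma is a routine consequence of the previous two, and is proved in Appendix~\ref{app:density}.

\begin{lemma}\label{lem:density}
Fix $\delta>0$. The following hold for all large $L$.
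\begin{enumerate}
\item[(i)] If $U\subset\Lambda_L$ is a Borel set and $\cW$ is an event of positive probability determined by $\omega\setminus U^{2R}$, then $\EE_L\big[(Y(U)-y|U|)^2\mid\cW\big]\le CR^d|U^1|$.
\item[(ii)] $\PP_L(\cT_\delta^c)\le\exp(-L^{d-1/2})$.
\end{enumerate}
\end{lemma}

A partition $\bH$ is \emph{polyhedral} if there is a finite union $\Sigma$ of closed $(d-1)$-dimensional simplices, of total area $\Per(\bH)$, such that each component of $\T\setminus\Sigma$ lies in a single part. We call $\Sigma$ its \emph{interface} and the simplices its \emph{faces}, and we require different faces to overlap in sets of zero area. The last lemma lists known geometric facts. Details and references are in Appendix~\ref{app:geometry}.

\begin{lemma}\label{lem:geometry}
Fix $m\ge2$ and measure the distance between partitions by $\|\one_\bE-\one_\bF\|$.
\begin{enumerate}
\item[(i)] $\Per$ is lower semicontinuous, and $\{\bE:\Per(\bE)\le M\}$ is compact for each $M$.
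\item[(ii)] For every $\bE$ and $\eta>0$ there are finitely many disjoint closed cubes $Q_j\subset\T$, arbitrarily oriented, with diameters less than $1/4$ and side lengths $r_j$, such that $\sum_jr_j^{d-1}\ge\Per(\bE)-\eta$ and the following holds. Each $Q_j$ is cut parallel to a face into halves $Q_j^\pm$ which satisfy $|Q_j^+\setminus E_{i}|+|Q_j^-\cap E_{i}|\le\eta r_j^d$ for some $i=i(j)$.
\item[(iii)] Every $\bE$ is a limit of polyhedral partitions whose perimeters converge to $\Per(\bE)$.
\item[(iv)] There is $v_d\in(0,1/3)$ such that for $0<v\le v_d$, the sets of least perimeter among those with $v\le|E|\le1-v$ are exactly the balls of volume $v$ and their complements.
\end{enumerate}
\end{lemma}

\section{Decoupling of distant regions}\label{sec:decoupling}

We take two independent configurations and exchange them inside a shell where both are dense. Exchanges of this type were used for Markov random fields by van den Berg~\cite{vdB}. Here the two configurations do not agree on the shell. It is enough that the points of the shell are connected both before and after the exchange.

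\begin{proof}[Proof of Lemma~\ref{lem:decoupling}]
For $q=1$ the two probabilities are equal, so let $q\ge2$. By increasing $C$ we may assume that $K$ is large. Let $\omega,\omega'\subset S^K$ be independent with the two conditional laws, and let $\mu$ be their joint law. With respect to two independent Poisson processes, $\mu$ has density proportional to $q^{k(\omega\cup\xi)+k(\omega'\cup\xi')}$.

Divide $\R^d$ into unit cubes, and each of these into $(2d)^d$ equal cells. Points in $*$-adjacent cells are within distance $1$. Call a unit cube \emph{full} if it is contained in $S^K$ and each of its cells contains a point of $\omega$ and a point of $\omega'$. Call it \emph{spoiled} if it is equal or $*$-adjacent to a cube that meets $S$ or is not full. Let $\gamma$ be the $*$-component of spoiled cubes that covers $S$, and let $\mathcal G=\{\gamma\subset S^{K/2}\}$.

We first check that
\begin{equation}\label{eq:shell}
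\mu(\mathcal G^c\mid\omega\cap S,\ \omega'\cap S)\le CD^de^{-cK}.
\end{equation}
By Lemma~\ref{lem:energy}, given both configurations outside a unit cube in $S^K$, this cube fails to be full with probability at most $p=2(2d)^d\exp(-z_-(2d)^{-d})$. On $\mathcal G^c$, take a self-avoiding $*$-path in $\gamma$ from $S$ to the complement of $S^{K/2}$. Follow it from its last visit to a cube that meets $S$ or is $*$-adjacent to one that does. For a suitable $c'=c'(d)>0$, the path has $j=\lfloor c'K\rfloor$ further cubes, each equal or $*$-adjacent to a cube in $S^K\setminus S$ that is not full. At least $j/3^d$ of these non-full cubes are distinct. Summing over the path and the non-full cubes bounds the left side of~\eqref{eq:shell} by $CD^d9^{dj}p^{j/3^d}$. This gives~\eqref{eq:shell} if $z_0$ is large.

On $\mathcal G$, let $V$ be the hull of $\gamma$. By convexity, $S\subset V\subset S^{K/2}$. Let $\Delta$ consist of the rim of $\gamma$ and the cubes of $V$ that are $*$-adjacent to the rim. No cube of the rim is spoiled, so $\Delta$ is a $*$-connected set of full cubes. Hence all points of $\omega$ in $\Delta$ belong to one cluster. Every edge between $V$ and its complement has both ends in $\Delta$. Therefore
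\[
k(\omega\cup\xi)=1+k_\Delta(\omega\cap V)+k_\Delta\big((\omega\setminus V)\cup\xi\big),
\]
where $k_\Delta$ counts the clusters of a configuration that have no point in $\Delta$. The same formula holds for $\omega'\cup\xi'$.

Now exchange $\omega\cap V$ and $\omega'\cap V$. The set of full cubes does not change, and so neither do $\mathcal G$, $V$ and $\Delta$. The formula thus applies to the new configurations too, and shows that $k(\omega\cup\xi)+k(\omega'\cup\xi')$ is unchanged. On the event that $V$ takes a given value, the map is an exchange in a deterministic set and leaves that event invariant, so it preserves the product of the Poisson laws. It therefore preserves the restriction of $\mu$ to $\mathcal G$. As $S\subset V$, we conclude from~\eqref{eq:shell} that
\[
\mu(\omega\in A)\ge\mu(\omega\in A,\ \mathcal G)=\mu(\omega'\in A,\ \mathcal G)\ge(1-CD^de^{-cK})\,\mu(\omega'\in A).\qedhere
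\]
\end{proof}

\section{Surface-order bounds}\label{sec:surface}

We begin with the form of cluster repulsion that we need.

\begin{definition}[Boxes and blocks]
Let $s_0\ge4$ be a constant, chosen below. Divide $\Lambda_L$ into \emph{boxes} of side length $s\in[s_0,2s_0]$. The \emph{block} of a box $b$ is the concentric cube $b^+$ of side length $3s$. The box $b$ is \emph{good} if each of $G(\omega\cap b)$ and $G(\omega\cap b^+)$ has exactly one component of diameter at least $s/2$, and \emph{bad} otherwise. The cluster of $G(\omega)$ containing these components is the \emph{main cluster} of the good box. Let $\Gamma$ be the set of bad boxes whose $*$-component of bad boxes has at least $\log L$ elements.
\end{definition}

Two $*$-adjacent good boxes have the same main cluster, since each lies in the block of the other. A large cluster that meets a good box is its main cluster, since it contains a path of diameter at least $s-1$ inside the block. The next lemma is \cite[Lemma~3.5]{HS} adapted to our measure.

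\begin{lemma}\label{lem:gamma}
One can choose $s_0$ so that $\PP_L(\#\Gamma\ge n)\le e^{-n}$ for all large $L$ and all $n\ge1$.
\end{lemma}

\begin{proof}
Let $p=p(d)>0$ be small. We can ensure that a box is bad with probability at most $p$, given the configuration outside its block. For $q=1$ we take $s_0$ large. Indeed, for each $a\in(0,1)$, the supercritical graph in a cube of side length $s$ has exactly one component of diameter at least $as$, with probability tending to $1$ as $s\to\infty$ (\cite{PenPis}, \cite[Proposition~10.13]{Penrose}). For $q\ge2$ we take $s_0=4$ and divide each box into $(16d)^d$ cells. A box is good if all the cells of its block are occupied, so Lemma~\ref{lem:energy} gives the bound for large $z_0$.

Among any $j$ boxes there are at least $j/5^d$ with disjoint blocks, so all $j$ are bad with probability at most $p^{j/5^d}$. A possible value of $\Gamma$ with $j$ boxes has at most $j/\log L$ components. There are at most $2^j$ choices for their sizes and $(L^d)^{j/\log L}=e^{dj}$ choices for one box in each. There are then at most $C_1^j$ choices for the components themselves, where $C_1=C_1(d)$ \cite[Lemma~9.3]{Penrose}. For small $p$, summing over $j\ge n$ proves the lemma.
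\end{proof}

\begin{lemma}\label{lem:repulsion}
For all large $L$ and every configuration, each $*$-component of the complement of $\Gamma$ meets at most one large cluster. Moreover, there are at most $1+C\#\Gamma/\log L$ large clusters.
\end{lemma}

\begin{proof}
Consider the hulls of the $*$-components of bad boxes that have fewer than $\log L$ elements. Any two of these hulls are nested or disjoint. The rim of each is a $*$-connected set of good boxes, which therefore share a main cluster. A box in the rim of a maximal hull lies in no hull. Otherwise that second hull would be disjoint from the first, so the box would be $*$-adjacent to the rim of the second hull, and hence bad.

We give each box $b\notin\Gamma$ an \emph{owner}. If $b$ lies in no hull, it is good and its owner is its main cluster. Otherwise its owner is the main cluster of the rim of the maximal hull containing $b$. By the previous paragraph, $*$-adjacent boxes outside $\Gamma$ have the same owner. A large cluster that meets $b$ is the owner of $b$. This is clear if $b$ is in no hull. If $b$ is in a maximal hull, the cluster must leave it, as hulls have diameter $O(\log L)$, and so it meets the rim. This proves the first assertion.

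Each box meets at most $C$ clusters, and each large cluster meets at least $2cR$ boxes. So at most $C\#\Gamma/R$ large clusters meet $cR$ or more boxes of $\Gamma$. To each of the other large clusters, associate the union of the $*$-components of $\Gamma^c$ that it meets. These unions are disjoint and have at least $cR$ boxes each. At most one of them contains more than half of all boxes. By the isoperimetric inequality for the discrete torus~\cite{BL}, each of the rest has at least $cR^{1-1/d}\ge c\log L$ faces on its boundary. All these faces belong to boxes of $\Gamma$, and the second assertion follows.
\end{proof}

We compare labellings with partitions as follows. Given a labelling with profile $f$ and a partition $\bF$, call a tile \emph{pure} if for some $i$ it lies in $LF_i$ and all large clusters meeting it have label $i$. On a pure tile, $\sum_i|f_i-\theta\one_{F_i}|=|\sum_if_i-\theta|$. On any other tile the left side exceeds the right side by at most $2\theta$. So if the tiles that are not pure have total volume $\alpha L^d$, then
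\begin{equation}\label{eq:pure}
\|f-\theta\one_\bF\|\le\delta+2\theta\alpha\qquad\text{on }\cT_\delta.
\end{equation}

\begin{claim}\label{claim:partition}
Fix $\delta,M>0$. For large $L$, on the event $\cT_\delta\cap\{\#\Gamma\le ML^{d-1}\}$, for every labelling there is a partition $\bF$ with the following properties. First, $\Per(\bF)\le C_0M$, where $C_0=C_0(d,q,z)$. Second, the profile $f$ of the labelling satisfies $\|f-\theta\one_\bF\|\le2\delta$. Third, each box outside $\Gamma$ that meets a large cluster with label $i$ lies in $LF_i$.
\end{claim}

\begin{proof}
Put each $*$-component of $\Gamma^c$ that meets a large cluster into the part given by the label of that cluster. This is unambiguous by Lemma~\ref{lem:repulsion}. Put all other boxes into the first part, and rescale by $1/L$. Every face between different parts belongs to a box of $\Gamma$, which bounds the perimeter. Tiles that do not meet $\Gamma$ are pure, and the others have total volume $O(L^{d-1}(\log L)^{3d})$. Now apply~\eqref{eq:pure}.
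\end{proof}

\begin{definition}[Walls and surface tension]
For an even integer $\ell$ and $\eps\in(0,1/2)$, consider the slab $S(\ell,\eps)=[-\ell/2,\ell/2)^{d-1}\times[-\eps\ell,\eps\ell]$. Its \emph{top layer} and \emph{bottom layer} are the parts where $x_d\ge\eps\ell-1$ and $x_d\le-\eps\ell+1$. Let $W(\ell,\eps)$ be the event that no path of $G(\omega\cap S(\ell,\eps))$ joins these two layers. Set
\[
\tau_\eps=\liminf_{\ell\to\infty}-\ell^{1-d}\log\PP_\infty(W(\ell,\eps)),\qquad\tau=\sup_{0<\eps<1/2}\tau_\eps.
\]
\end{definition}

The event $W(\ell,\eps)$ occurs if the slab has no point with $0\le x_d<1$, so $\tau\le z_+$. Every rotated copy of it has the same probability, which is why the Euclidean perimeter appears in our results. We do not need to know that the lower limit is a limit, because the next lemma uses a single value of $\ell$.

\begin{lemma}\label{lem:wall}
Let $\bH$ be a polyhedral partition with interface $\Sigma$, and let $\zeta>0$. There are a constant $h$ and, for all large $L$, a decreasing event $\cW$ determined by $\omega\cap(L\Sigma)^h$, such that
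\[
\PP_L(\cW)\ge\exp\big(-(\tau\Per(\bH)+\zeta)L^{d-1}\big).
\]
On $\cW$ the clusters can be labelled so that, for each $i$, every point of $\omega$ in $LH_i\setminus(L\Sigma)^h$ has label $i$.
\end{lemma}

\begin{proof}
Fix a small $\eps>0$. Then fix $\ell$ so large that $\eps\ell\ge2$ and the factor in Lemma~\ref{lem:decoupling} with $D=\sqrt d\,\ell$ and $K=\eps\ell/2$ is at least $1/2$. As $\tau_\eps\le\tau$, we can choose $\ell$ so that also $\frac12\PP_\infty(W(\ell,\eps))\ge\exp(-(\tau+\eps)\ell^{d-1})$.

On each face of $L\Sigma$, place copies of $S(\ell,\eps)$ parallel to the face and centred at the points of a square grid of mesh $(1+\eps)\ell$, aligned with the grid. Keep only those at distance at least $\ell$ from the boundary of that face and from all other faces. The remaining slabs are at least $\eps\ell$ apart, and there are at most $\Per(\bH)(L/\ell)^{d-1}$ of them. Applying Lemma~\ref{lem:decoupling} to one slab at a time, the copies of $W(\ell,\eps)$ all occur with probability at least $\exp(-(\tau+\eps)\Per(\bH)L^{d-1})$.

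Let $U$ consist of the locations within distance $1$ of the lateral boundary of a slab, together with those outside all slabs and within distance $1$ of $L\Sigma$. Each lateral boundary contributes volume at most $C\eps\ell^{d-1}$, and the slabs cover all but a fraction $C\eps+o(1)$ of $L\Sigma$. So $|U|\le(C\eps\Per(\bH)+o(1))L^{d-1}$. Let $\cW$ be the event that all the copies of $W(\ell,\eps)$ occur and $\omega\cap U=\emptyset$. Deleting points preserves $W(\ell,\eps)$, so~\eqref{eq:delete} gives the required bound on $\PP_L(\cW)$ if $\eps$ is small. We take $h=\ell$.

Suppose that $\cW$ occurs. Give a point outside all slabs the label of the part of $L\bH$ containing it. The $1$-neighbourhood of a slab is cut by $L\Sigma$ into an upper and a lower half, each lying in one part. Give a point in the slab the label of the upper half if it is connected to the top layer within the slab, and the label of the lower half otherwise.

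It remains to check that the two ends of each edge have the same label. If both are outside all slabs, the edge does not cross $L\Sigma$, since $U$ is empty. If both are in one slab, they are connected within it. An edge that leaves a slab cannot cross the lateral boundary or reach another slab. So it joins the top layer to the upper half, or the bottom layer to the lower half. The labels agree by definition in the first case, and by $W(\ell,\eps)$ in the second.
\end{proof}

For this labelling, all tiles that miss $(L\Sigma)^h$ are pure with respect to $\bH$. So by~\eqref{eq:pure}, for large $L$ its profile satisfies
\begin{equation}\label{eq:wallprofile}
\|f-\theta\one_\bH\|\le2\delta\qquad\text{on }\cW\cap\cT_\delta.
\end{equation}

\begin{claim}\label{claim:positive}
We have $\tau>0$.
\end{claim}

\begin{proof}
Let $\bH$ split $\T$ into two equal slabs, so that $\Per(\bH)=2$. By lower semicontinuity there is $\delta>0$ such that $\Per(\bF)>1$ whenever $\theta\|\one_\bF-\one_\bH\|\le4\delta$. Let $M=1/C_0$. By~\eqref{eq:wallprofile} and Claim~\ref{claim:partition}, the event $\cW\cap\cT_\delta\cap\{\#\Gamma\le ML^{d-1}\}$ is empty for large $L$. Lemmas~\ref{lem:wall}, \ref{lem:density} and~\ref{lem:gamma} give
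\[
e^{-(2\tau+\zeta)L^{d-1}}\le e^{-L^{d-1/2}}+e^{-ML^{d-1}}.
\]
Since $\zeta>0$ is arbitrary, $2\tau\ge M$.
\end{proof}

We now show that an approximate interface is not much more likely than a wall. For even $\ell$, divide the cube $Q=[-\ell/2,\ell/2)^d$ into unit cubes, and into an upper and a lower half by the hyperplane $x_d=0$. Let $A(\ell,\eta)$ be the event that each component of $G(\omega\cap Q)$ of diameter at least $\sqrt\ell$ can be declared \emph{upper} or \emph{lower} so that at most $\eta\ell^d$ unit cubes are wrong. Here a unit cube is \emph{wrong} if it is in the upper half and meets a lower component, or is in the lower half and meets an upper component. The choice of layers in the next proof is the minimal section argument of~\cite{BBBP,Bodineau}, and the deletion is that of~\cite{HS}.

\begin{lemma}\label{lem:interface}
For every $\tau'<\tau$ there is $\eta_0>0$ such that $\PP_\infty(A(\ell,\eta_0))\le\exp(-\tau'\ell^{d-1})$ for all large even $\ell$.
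\end{lemma}

\begin{proof}
Choose $\eps$ with $\tau_\eps>\tau'$, and put $\alpha=4\eta_0/\eps$, which we may assume to be less than $1$. Suppose that $A(\ell,\eta_0)$ occurs. For each integer $j$ consider the layer $Q\cap\{j\le x_d<j+1\}$. There are at least $\eps\ell/4$ layers with $\eps\ell/3\le j\le2\eps\ell/3$, so one of them contains at most $\alpha\ell^{d-1}$ wrong cubes. The same is true for a layer with $-2\eps\ell/3\le j\le-\eps\ell/3$. Let $U$ be the union of the wrong cubes in these two layers.

A path across the slab $S(\ell,\eps)$ has a vertex in each of the two layers, because its steps have length at most $1$. It also lies in a component of diameter at least $\sqrt\ell$, which is either upper or lower. In both cases it has a vertex in $U$. Hence $\omega\setminus U\in W(\ell,\eps)$.

A set of size $n$ has at most $(e/\alpha)^{\alpha n}$ subsets of size at most $\alpha n$. So $U$ takes at most $\ell^2(e/\alpha)^{2\alpha\ell^{d-1}}$ values, each of volume at most $2\alpha\ell^{d-1}$. Summing~\eqref{eq:delete} over them gives
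\[
\PP_\infty(A(\ell,\eta_0))\le\ell^2\exp\Big(2\alpha\big(\log(e/\alpha)+z_+\big)\ell^{d-1}\Big)\,\PP_\infty(W(\ell,\eps)).
\]
It suffices to take $\eta_0$ so small that $2\alpha(\log(e/\alpha)+z_+)<\tau_\eps-\tau'$.
\end{proof}

For a labelling, let $U_i$ be the union of the boxes that meet a large cluster with label $i$. Let $\mathcal S(\bE,\delta)$ be the event that some labelling has $|U_i\setminus LE_i|\le\delta L^d$ for all $i$.

\begin{lemma}\label{lem:local}
For every partition $\bE$ and $\zeta>0$ there is $\delta>0$ such that, for all large $L$,
\[
\PP_L(\mathcal S(\bE,\delta))\le\exp\big(-(\tau\Per(\bE)-\zeta)L^{d-1}\big).
\]
\end{lemma}

\begin{proof}
Fix $\tau'\in(0,\tau)$, and let $\eta_0$ be given by Lemma~\ref{lem:interface}. For a small $\eta>0$, take the cubes $Q_j$ of Lemma~\ref{lem:geometry}(ii). Shrink $LQ_j$ about its centre to a cube $\widetilde Q_j$ whose side length $\ell_j$ is the largest even integer not exceeding $r_jL$.

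Suppose that $\mathcal S(\bE,\delta)$ occurs. Fix $j$ and write $i=i(j)$. For large $L$ we have $\sqrt{\ell_j}\ge R$, so a component of $G(\omega\cap\widetilde Q_j)$ of diameter at least $\sqrt{\ell_j}$ is part of a large cluster. Declare it upper if that cluster has label $i$, and lower otherwise. We have
\[
\Big|LQ_j^+\cap\bigcup_{i'\ne i}U_{i'}\Big|+|LQ_j^-\cap U_i|\le(m\delta+\eta r_j^d)L^d.
\]
Each wrong unit cube meets a box contained in one of the two sets on the left, apart from $O(L^{d-1})$ unit cubes near the boundaries of the halves. So there are at most $C(m\delta+\eta r_j^d)L^d+O(L^{d-1})$ wrong cubes. This is less than $\eta_0\ell_j^d$ for all $j$ and all large $L$, provided that $\eta$ is small in terms of $\eta_0$ and then $\delta$ is small in terms of the $r_j$.

Thus a copy of $A(\ell_j,\eta_0)$ occurs in each $\widetilde Q_j$. These cubes are at distance of order $L$ from one another. Lemma~\ref{lem:decoupling} with $K=R$ and Lemma~\ref{lem:interface} give
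\[
\PP_L(\mathcal S(\bE,\delta))\le\prod_j2e^{-\tau'\ell_j^{d-1}}\le\exp\big(-(\tau'(\Per(\bE)-\eta)-o(1))L^{d-1}\big).
\]
Taking $\tau'$ close to $\tau$ and $\eta$ small completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ldp}]
We have seen that $0<\tau<\infty$. Let $\cF$ be open with $J(\cF)<\infty$, and let $\zeta>0$. By Lemma~\ref{lem:geometry}(iii) there is a polyhedral $\bH$ with $\theta\one_\bH\in\cF$ and $\Per(\bH)\le J(\cF)+\zeta$. For small $\delta$, \eqref{eq:wallprofile} gives $p_L(\cF)\ge\PP_L(\cW)-\PP_L(\cT_\delta^c)$. The lower bound follows from Lemmas~\ref{lem:wall} and~\ref{lem:density}(ii).

Now let $\cF$ be closed, and fix $M,\zeta>0$. For each partition $\bE$ choose $\delta_\bE>0$ as follows. If $\theta\one_\bE\notin\cF$, we require its distance from $\cF$ to exceed $2\theta\delta_\bE$. Otherwise we require Lemma~\ref{lem:local} to hold with $2\delta_\bE$ in place of $\delta$. Cover the compact set $\{\Per\le C_0M\}$ by finitely many balls with centres $\bE$ and radii $\delta_\bE$. Choose $\delta>0$ so that $2\delta\le\theta\delta_\bE$ for each centre.

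Suppose that $\cT_\delta$ occurs, that $\#\Gamma\le ML^{d-1}$, and that some labelling has profile $f\in\cF$. The partition $\bF$ of Claim~\ref{claim:partition} lies within $\delta_\bE$ of one of the centres $\bE$. Then $\|f-\theta\one_\bE\|\le2\theta\delta_\bE$, which forces $\theta\one_\bE\in\cF$ and so $\Per(\bE)\ge J(\cF)$. Also $U_i$ is covered by $LF_i$ and the boxes of $\Gamma$, so $\mathcal S(\bE,2\delta_\bE)$ occurs if $L$ is large. A union bound, with Lemmas~\ref{lem:density}(ii), \ref{lem:gamma} and~\ref{lem:local}, gives
\[
\limsup_{L\to\infty}L^{1-d}\log p_L(\cF)\le-\min\{M,\ \tau J(\cF)-\zeta\}.
\]
Let $M\to\infty$ and $\zeta\to0$.
\end{proof}

\section{The shape of the droplet}\label{sec:shape}

Proposition~\ref{prop:ldp} only controls particle numbers up to $o(L^d)$. The next result shows that fixing them exactly costs nothing more at surface order.

\begin{proposition}\label{prop:canonical}
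In the setting of Theorem~\ref{thm:mixture}, $\liminf_{L\to\infty}L^{1-d}\log\PP_L(\mathcal N_L)\ge-\tau I(\bv)$.
\end{proposition}

\begin{proof}
Define $v_i^L$ for $i<q$ by
\begin{equation}\label{eq:target}
N_i=\Big(\frac{\rho-\theta_R}{q}+\theta_Rv_i^L\Big)L^d,
\end{equation}
and put $v_q^L=1-\sum_{i<q}v_i^L$. Then $v_i^L\to v_i$ for all $i$. We first build walls that enclose exactly these volumes.

Fix $\bE\in\mathcal M(\bv)$ and $\zeta\in(0,1)$. Let $V\subset\T$ be a union of $q$ disjoint closed axis-parallel cubes of side length at most $\zeta$, such that $|E_i\cap V|>0$ for all $i$. Take a polyhedral partition $\bH$, with interface $\Sigma$, such that $\Per(\bH)\le I(\bv)+\zeta$ and $\|\one_\bH-\one_\bE\|\le\frac12\min_i|E_i\cap V|$. For large $L$ the numbers $v_i^L-|H_i\setminus V|$ are positive, and they sum to $|V|$. Cut $V$ by $q-1$ hyperplanes orthogonal to the first axis into pieces $V_i^L$ with these volumes. Then $H_i^L=(H_i\setminus V)\cup V_i^L$ has volume $v_i^L$.

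Let $\Sigma'$ be the union of $\partial V$ and the cuts, so that $|(L\Sigma')^1|\le C\zeta L^{d-1}$ for large $L$. Let $\cW$ be the event given by Lemma~\ref{lem:wall} for $\bH$, and put $\cW'=\cW\cap\{\omega\cap(L\Sigma')^1=\emptyset\}$. As $\cW$ is decreasing, \eqref{eq:delete} gives
\begin{equation}\label{eq:Wprime}
\PP_L(\cW')\ge\exp\big(-(\tau I(\bv)+C\zeta)L^{d-1}\big).
\end{equation}
On $\cW'$ each cluster lies either outside $LV$ or inside one of the pieces $LV_i^L$. In the first case keep its label from Lemma~\ref{lem:wall}, and in the second give it label $i$. Put $Z=(L\Sigma\cup L\Sigma')^{3R}$. Then $|Z|=O(RL^{d-1})$, and every point of $\omega$ in $LH_i^L\setminus Z$ has label $i$.

Let $u=L^{d-2/3}$, let $n$ be the number of isolated points, and let $M$ be a large constant. Conditionally on $\cW'$, each of the following has probability tending to $1$.
\begin{enumerate}
\item We have $\#\Gamma\le ML^{d-1}$ and $\#(\omega\cap Z)\le u$. Indeed, by Lemmas~\ref{lem:gamma} and~\ref{lem:energy} these fail with unconditional probability at most $e^{-ML^{d-1}}+2^{-u}e^{z_+|Z|}$, which is negligible compared with~\eqref{eq:Wprime}.
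\item For each $i$, the large clusters with label $i$ have $\theta_Rv_i^LL^d+O(u)$ points, and the small clusters of colour $i$ have $(\rho-\theta_R)L^d/q+O(u)$ points. Also $n\ge\iota L^d/2$. For this, apply Lemma~\ref{lem:density}(i) and Chebyshev's inequality to the sets $LH_i^L\setminus Z$ and $\Lambda_L\setminus Z$, noting that $R^dL^d=o(u^2)$. The points in $Z$ are covered by the first item.
\item For each $i$, there are $n/q+O(u)$ isolated points of colour $i$. This holds because their number is binomial given $\omega$, and $n\le CL^d$.
\end{enumerate}
Let $a_i$ count the points that are in a large cluster with label $i$, or in a small cluster of colour $i$ with at least two points. By~\eqref{eq:target} and the three items, with probability at least $\PP_L(\cW')/2$ the event $\cW'$ occurs and
\begin{equation}\label{eq:almost}
\#\Gamma\le ML^{d-1},\qquad n\ge\iota L^d/2,\qquad|N_i-a_i-n/q|\le Cu\quad\text{for all }i<q.
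\end{equation}
This event involves neither the colours of the large clusters nor those of the isolated points. We condition on $\omega$ and on all the other colours.

By Lemma~\ref{lem:repulsion} there are $O(L^{d-1}/\log L)$ large clusters, so their colours equal their labels with probability $\exp(-o(L^{d-1}))$. Put $b_i=N_i-a_i$ for $i<q$ and $b_q=n-\sum_{i<q}b_i$. By~\eqref{eq:almost} these are positive integers within $O(u)$ of $n/q$. By the standard lower bound for multinomial probabilities, the isolated points receive each colour $i$ exactly $b_i$ times with probability at least
\[
(n+1)^{-q}\exp\Big(-\sum_ib_i\log\frac{qb_i}{n}\Big)\ge(n+1)^{-q}\exp\Big(-\frac qn\sum_i\Big(b_i-\frac nq\Big)^2\Big)=\exp\big(-O(L^{d-4/3})\big).
\]
The two colouring events are conditionally independent, and together they imply $\mathcal N_L$. Hence $\PP_L(\mathcal N_L)\ge\PP_L(\cW')\exp(-o(L^{d-1}))$. The result follows from~\eqref{eq:Wprime} on letting $\zeta\to0$.
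\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:fluid} and~\ref{thm:mixture}]
For $\delta>0$ and $\eps\ge0$, let $\cF(\delta,\eps)$ be the closed set of $f\in L^1(\T)^q$ such that $|\int f_i-\theta v_i|\le2\delta$ for all $i<q$, and $\|f-\theta\one_\bE\|\ge\eps$ for all $\bE\in\mathcal M(\bv)$. Then
\begin{equation}\label{eq:gap}
\lim_{\delta\downarrow0}J(\cF(\delta,\eps))\ge I(\bv),\quad\text{with strict inequality if }\eps>0.
\end{equation}
Indeed, if the limit is finite, Lemma~\ref{lem:geometry}(i) gives a partition with volumes $\bv$ whose perimeter is at most the limit, and whose distance from $\mathcal M(\bv)$ is at least $\eps/\theta$.

The colours of the large clusters form a $q$-labelling. Let $f$ be its profile. On $\cT_\delta$ we have $\|\sigma[\omega_i]-\rg-f_i\|_1\le\delta$ for all $i$. So $f\in\cF(\delta,0)$ on $\mathcal N_L\cap\cT_\delta$ when $L$ is large. Proposition~\ref{prop:ldp}, Lemma~\ref{lem:density}(ii) and~\eqref{eq:gap} give $\limsup L^{1-d}\log\PP_L(\mathcal N_L)\le-\tau I(\bv)$. Proposition~\ref{prop:canonical} is the matching lower bound.

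Now fix $\eps>0$ and choose $\delta<\eps/q$ with $J(\cF(\delta,\eps))>I(\bv)$. Suppose that $\mathcal N_L$ occurs and that the infimum in Theorem~\ref{thm:mixture} is at least $2\eps$. Since $\rl-\rg=\theta$, either $\cT_\delta$ fails or $f\in\cF(\delta,\eps)$. Both events have probability $o(\PP_L(\mathcal N_L))$. This proves Theorem~\ref{thm:mixture}. Theorem~\ref{thm:fluid} is the case $q=2$, $z=\beta$, combined with Lemma~\ref{lem:geometry}(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rgg}]
Let $\mathcal D_L=\{\#\cC_1\le(1-v)\theta L^d\}$, and let $P=d\gamma_d^{1/d}v^{1-1/d}$ be the perimeter of a ball of volume $v$. By Lemma~\ref{lem:density}(ii) we may work on $\cT_\delta$, for $\delta$ as small as we like. Define the \emph{mass} of a set of points to be its size divided by $\theta L^d$. On $\cT_\delta$ the large clusters have total mass $1+O(\delta)$. A small cluster meets at most $2^d$ tiles, so it has mass $O(\delta)+o(1)$.

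For the lower bound, apply Proposition~\ref{prop:ldp} with $m=2$ to the open set where $\int f_1$ and $\int f_2$ are both less than $(1-v)\theta$. Balls of volume slightly above $v$ show that its value of $J$ is at most $P$. A labelling with such a profile implies $\mathcal D_L$.

For the upper bound, list the large clusters in decreasing order of mass. Give label $1$ to the shortest initial segment of mass at least $1/3$, and label $2$ to the rest. The segment is either a single cluster or has mass less than $2/3$. So on $\mathcal D_L$ the profile lies in the closed set $\cF=\{\theta/3\le\int f_1\le(1-v)\theta\}$. By Lemma~\ref{lem:geometry}(iv), $J(\cF)=P$, and this gives the stated limit.

The value $P$ is attained only by the partitions $(B^c,B)$. By compactness, removing an open neighbourhood of their profiles from $\cF$ strictly increases $J$. So, given $\mathcal D_L$, with high probability $f$ is arbitrarily close to some $\theta(\one_{B^c},\one_B)$. As $1-v>2/3$, the initial segment is then the single cluster $\cC_1$.

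It remains to show that $\cC_2$ carries almost all the mass with label $2$. Fix $\eps\in(0,v/3)$, and suppose that every cluster with label $2$ has mass at most $v-\eps$. These clusters have total mass close to $v$, so they can be split into two groups of mass at least $\eps/2$ each. This gives a $3$-labelling with profile in the closed set
\[
\cF'=\Big\{\theta/3\le\int f_1\le(1-v)\theta,\quad\int f_2\ge\eps\theta/2,\quad\int f_3\ge\eps\theta/2\Big\}.
\]
The infimum $J(\cF')$ is attained at some $\bE$, and $\Per(\bE)\ge\Per(E_1)\ge P$. Equality would mean that $E_2$ and $E_3$ divide a ball into two parts of positive volume with no interface inside it, which is impossible. So $J(\cF')>P$, and such a labelling exists with probability $o(\PP_L(\mathcal D_L))$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:density}}\label{app:density}

Whether a point $x\in\omega$ lies in a large cluster is determined by $\omega\cap B(x,R+1)$. Also, given $\omega$, counts in sets more than $R$ apart are independent, since no small cluster meets two such sets.

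(i) Intersect $U$ with a grid whose cells have diameter between $1/2$ and $1$. This splits $U$ into at most $C|U^1|$ pieces. For a piece $w$, put $X_w=Y(w)-y|w|$ and $\overline X_w=\EE_L[X_w\mid\omega]$. By Lemma~\ref{lem:energy}, $\EE_L[X_w^2\mid\cW]\le C$. So the pairs of pieces within distance $4R$ of each other contribute at most $CR^d|U^1|$ to the second moment.

For any other pair, $\EE_L[X_wX_{w'}\mid\cW]=\EE_L[\overline X_w\overline X_{w'}\mid\cW]$. The variable $\overline X_w+y|w|$ is nonnegative, is determined by the points in a ball $S$ of radius $R+2$ centred in $w$, and has mean $y|w|$ under $\PP_\infty$. Lemma~\ref{lem:decoupling} with $K=R/2$ gives
\[
\big|\EE_L[\overline X_w\mid\omega\setminus S^K]\big|\le CR^de^{-cR}.
\]
Both $\cW$ and $\overline X_{w'}$ are determined by $\omega\setminus S^K$. So these pairs contribute at most $C|U^1|L^dR^de^{-cR}$ in total, which is at most $|U^1|$ for large $L$.

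(ii) For a tile $Q$, let $D_Q=\big|Y(Q)/|Q|-y\big|$ and $g_Q=\EE_L[e^{D_Q}\mid\omega]$. Tiles have side length much greater than $R$, so (i) gives $\EE_LD_Q^2\to0$. By Lemma~\ref{lem:energy}, $\EE_Le^{2D_Q}$ is bounded. Hence $\EE_Lg_Q\to1$, uniformly in $Q$. The variable $g_Q$ is determined by $\omega\cap Q^{R+1}$, so Lemma~\ref{lem:decoupling} gives $\EE_L[g_Q\mid\omega\setminus Q^{2R+1}]\le1+o(1)$.

Let $n_L\asymp L^d/(\log L)^{3d}$ be the number of tiles. Split the tiles into $3^d$ classes, none containing two $*$-adjacent tiles. For each class, $\EE_L\exp(\sum_QD_Q)=\EE_L\prod_Qg_Q\le e^{o(n_L)}$. By Markov's inequality, the sum of $D_Q$ over all tiles exceeds $\delta n_L/2$ with probability at most
\[
3^d\exp\big(-(3^{-d}\delta/2-o(1))n_L\big).
\]
Since $\theta_R\to\theta$ and $n_L/L^{d-1/2}\to\infty$, a union bound over the $q+1$ counts that define $\cT_\delta$ finishes the proof.\qed

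\section{Proof of Lemma~\ref{lem:geometry}}\label{app:geometry}

Part (i) is the compactness and semicontinuity theorem for sets of finite perimeter \cite[Section~3.3]{AFP}.

For (ii), let $\nu$ be the $(d-1)$-dimensional Hausdorff measure on the union of the reduced boundaries of the $E_i$. Its total mass is $\Per(\bE)$ \cite[Section~4.4]{AFP}. At $\nu$-almost every $x$, the blow-ups of some $E_i$ converge to a half-space, and $\nu(B(x,r))/(\gamma_{d-1}r^{d-1})\to1$ as $r\to0$ \cite[Theorems~3.59 and~2.63]{AFP}. Let $\eta'>0$. Fix finitely many disjoint closed cubes of a common side length $a$ in the unit ball, each bisected parallel to a face by the equatorial hyperplane, which cover a fraction at least $1-\eta'$ of the equatorial disc. The Vitali--Besicovitch theorem \cite[Theorem~2.19]{AFP} gives finitely many disjoint closed balls of radii $r<1/8$ that carry all but $\eta'$ of the mass of $\nu$. We may require each of them to have $\nu$-measure at most $(1+\eta')\gamma_{d-1}r^{d-1}$, and the relevant $E_i$ to differ from the half-space inside it by volume at most $\eta(ar)^d$. Place a scaled and rotated copy of the fixed cubes in each ball. Then $\sum_jr_j^{d-1}\ge(1-\eta')(\Per(\bE)-\eta')/(1+\eta')$, which is enough when $\eta'$ is small.

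For (iii), cut $\T$ open along coordinate hyperplanes of $\nu$-measure zero. By~\cite{BCG}, a partition of the resulting open cube into finitely many sets of finite perimeter is an $L^1$ limit of polyhedral partitions, with convergence of the total perimeter inside the cube. By lower semicontinuity, the perimeter of each part then converges. This implies that the traces on the boundary of the cube converge in $L^1$ \cite[Theorem~3.88]{AFP}. The traces of $\bE$ on opposite faces agree, so the perimeter created by gluing these faces back together tends to zero.

For (iv), Morgan and Johnson~\cite{MJ} show that there is $v_*>0$ such that in $\T$ the sets of least perimeter with a given volume at most $v_*$ are the round balls. By (i), the perimeter is bounded away from zero on sets with $v_*\le|E|\le1-v_*$. The perimeter of a ball is strictly increasing in its volume and tends to zero with it, so any sufficiently small $v_d$ works.\qed

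\begin{thebibliography}{99}\small

\bibitem{ABCP} G.~Alberti, G.~Bellettini, M.~Cassandro and E.~Presutti. Surface tension in Ising systems with Kac potentials. \emph{J. Stat. Phys.} 82, 1996.

\bibitem{ACC} K.~Alexander, J.~T.~Chayes and L.~Chayes. The Wulff construction and asymptotics of the finite cluster distribution for two-dimensional Bernoulli percolation. \emph{Comm. Math. Phys.} 131, 1990.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

\bibitem{BBBP} O.~Benois, T.~Bodineau, P.~Butt\`a and E.~Presutti. On the validity of van der Waals theory of surface tension. \emph{Markov Process. Related Fields} 3, 1997.

\bibitem{vdB} J.~van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152, 1993.

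\bibitem{Bodineau} T.~Bodineau. The Wulff construction in three and more dimensions. \emph{Comm. Math. Phys.} 207, 1999.

\bibitem{BL} B.~Bollob\'as and I.~Leader. Edge-isoperimetric inequalities in the grid. \emph{Combinatorica} 11, 1991.

\bibitem{BCG} A.~Braides, S.~Conti and A.~Garroni. Density of polyhedral partitions. \emph{Calc. Var. Partial Differential Equations} 56, 2017.

\bibitem{double} M.~Carri\'on \'Alvarez, J.~Corneli, G.~Walsh and S.~Beheshti. Double bubbles in the three-torus. \emph{Experiment. Math.} 12, 2003.

\bibitem{Cerf} R.~Cerf. Large deviations for three dimensional supercritical percolation. \emph{Ast\'erisque} 267, 2000.

\bibitem{CP1} R.~Cerf and \'A.~Pisztora. On the Wulff crystal in the Ising model. \emph{Ann. Probab.} 28, 2000.

\bibitem{CP2} R.~Cerf and \'A.~Pisztora. Phase coexistence in Ising, Potts and percolation models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 37, 2001.

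\bibitem{CCK} J.~T.~Chayes, L.~Chayes and R.~Koteck\'y. The analysis of the Widom--Rowlinson model by stochastic geometric methods. \emph{Comm. Math. Phys.} 172, 1995.

\bibitem{DKS} R.~Dobrushin, R.~Koteck\'y and S.~Shlosman. \emph{Wulff Construction: A Global Shape from Local Interaction}. American Mathematical Society, 1992.

\bibitem{GH} H.-O.~Georgii and O.~H\"aggstr\"om. Phase transition in continuum Potts models. \emph{Comm. Math. Phys.} 181, 1996.

\bibitem{GK} H.-O.~Georgii and T.~K\"uneth. Stochastic comparison of point random fields. \emph{J. Appl. Probab.} 34, 1997.

\bibitem{HS} M.~H.~Haaland and A.~\v{S}arkovi\'c. Mixing time of the random walk on the giant component of the random geometric graph. arXiv preprint, December 2025.

\bibitem{HJKP} F.~den Hollander, S.~Jansen, R.~Koteck\'y and E.~Pulvirenti. The Widom--Rowlinson model: mesoscopic fluctuations for the critical droplet. arXiv:1907.00453.

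\bibitem{MJ} F.~Morgan and D.~L.~Johnson. Some sharp isoperimetric theorems for Riemannian manifolds. \emph{Indiana Univ. Math. J.} 49, 2000.

\bibitem{Penrose} M.~Penrose. \emph{Random Geometric Graphs}. Oxford University Press, 2003.

\bibitem{PenPis} M.~D.~Penrose and \'A.~Pisztora. Large deviations for discrete and continuous percolation. \emph{Adv. in Appl. Probab.} 28, 1996.

\bibitem{Pete} G.~Pete. A note on percolation on $\Z^d$: isoperimetric profile via exponential cluster repulsion. \emph{Electron. Commun. Probab.} 13, 2008.

\bibitem{Ruelle} D.~Ruelle. Existence of a phase transition in a continuous classical system. \emph{Phys. Rev. Lett.} 27, 1971.

\bibitem{WR} B.~Widom and J.~S.~Rowlinson. New model for the study of liquid--vapor phase transitions. \emph{J. Chem. Phys.} 52, 1970.

\end{thebibliography}

\end{document}
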